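\documentclass[12pt]{amsart}
\usepackage[left=3cm,top=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\E}{{\mathcal E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\indeg}{\operatorname{indeg}}
\newcommand{\ex}{\operatorname{ex}}

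\begin{document}

\title[Brill--Noether existence on graphs]{Brill--Noether existence on graphs, energy minimization, and spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05C05, 05C48, 05C57, 05C81, 14T15}

\begin{abstract}
We prove Baker's Brill--Noether existence conjecture, in every rank and degree, for all graphs whose average valence exceeds an absolute constant. For graphs of minimum valence at least three we prove it whenever $r+1$ and $g-d+r$ exceed an absolute constant, which covers the half-canonical degree in large genus. Both statements follow from a theorem about arbitrary graphs. The divisors come either from random spanning trees or from an integer energy minimization problem.
\end{abstract}

\maketitle

\section{Introduction}

Special divisors are studied on algebraic curves, on metric graphs, and on finite graphs, where linear equivalence is generated by chip-firing moves \cite{BN}. A curve of genus $g$ carries a divisor of degree $d$ and rank at least $r$ as soon as
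\begin{equation}\label{BNineq}
(r+1)(g-d+r)\le g \ .
\end{equation}
Baker transferred this theorem to metric graphs by specialization, and conjectured that it holds for finite graphs as well \cite[Conjecture 3.9(1)]{Baker}. The difficulty is that specialization produces chips in the interiors of edges, while the conjecture asks for chips at the vertices. See \cite{BJ} for a survey.

\medskip

The conjecture is known in genus at most five \cite{AR} and for some special families, such as complete graphs and cactus graphs; a recent account is given in \cite{Man2}.\footnote{An argument of Caporaso for the general case has a gap; see \cite{BJ}.} The work closest to ours is that of Manjunath. He proved a version with real coefficients for multigraphs with $n$ vertices and at least $n(n-1)$ edges \cite{Man1}. He also used the energy pairing to prove the conjecture up to a constant factor, in degrees close to $g-1$, for certain regular expanders and random regular graphs \cite{Man2}.

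\medskip

Our main result, Theorem~\ref{MainThm}, implies that there is an absolute constant $C$ such that Baker's conjecture holds for a graph with $m$ edges whenever
\[
\min(r+1,\,g-d+r)\ \ge\ (2m/g)^C \ .
\]
No regularity or expansion is assumed, and nothing is lost in \eqref{BNineq}. We deduce the \emph{full conjecture for every graph of sufficiently large average valence} (Theorem~\ref{DenseThm}). For graphs of minimum valence at least three we obtain all cases in which $r+1$ and $g-d+r$ exceed an absolute constant (Corollary~\ref{StableCor}).

\medskip

The proof develops two ideas of Baker and Shokrieh \cite{BS}. The first is their method of sampling a spanning tree by choosing a random divisor class and reducing it. We use it in the opposite direction: a random class has large rank if a random spanning tree is very unlikely to have small external activity. We show that this is so whenever a substantial part of the graph can be cut into small pieces by removing few edges (Proposition~\ref{TreeProp}).

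\medskip

The second idea is that reduced divisors are the solutions of an integer energy minimization problem. We need it when the pieces are expanders that are too big for the random method and too small to give the required rank individually. Minimizing an energy over bounded integer functions gives a candidate divisor (Lemma~\ref{MinLemma}). If the candidate fails, its failure is witnessed by a potential function, and the level sets of this function set up a new minimization problem with a much greater range (Proposition~\ref{RaiseProp}). After six rounds the range exceeds what a graph with unit resistances can support.

\medskip

We do not prove the conjecture for all graphs. Sparse graphs in small rank, which include the gonality conjecture for trivalent graphs, are not covered, and neither are graphs with heavily subdivided edges; see Remark~\ref{LimitRmk}.

\medskip

Notation is collected in \S\ref{NotationSec}. In \S\ref{PotentialSec} we bound ranks from below using the maximum principle and apply this to expanders. Random spanning trees are treated in \S\ref{TreeSec}. The main theorem is proved in \S\ref{EnergySec}, and its applications are given in \S\ref{AppSec}.

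\section{Notation and Terminology}\label{NotationSec}

Graphs are finite, connected and loopless, and multiple edges are allowed. A graph $G$ has $n$ vertices, $m$ edges and genus $g=m-n+1$. For $S\subseteq V(G)$ we write $\vol(S)$ for the sum of the valences $\val(v)$ over $S$, $m(S)$ for the number of edges inside $S$, $\partial(S)$ for the number of edges with exactly one end in $S$, and $\chi_S$ for the characteristic function. The \emph{components} of $S$ are those of the subgraph it induces. A subscript $H$ means that a quantity is computed in the subgraph $H$ for the set $S\cap V(H)$, and $m_H$ is the number of edges of $H$. Sums over $vw$ run over edges, with multiplicity. The bracket $[\,\cdot\,]$ is $1$ or $0$ according as the statement inside it is true or false.

\medskip

For a divisor $D$ put $D(S)=\sum_{v\in S}D(v)$. The principal divisor $\Delta(f)$ of $f:V(G)\to\ZZ$ has coefficient $\sum_{vw}(f(v)-f(w))$ at $v$. Its \emph{energy}, in the sense of \cite[\S3.3]{BS}, is
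\[
\E(\Delta(f))=\sum_{vw}(f(v)-f(w))^2 \ .
\]
Let $h^0(D)$ be the least degree of an effective divisor $E$ such that $D-E$ is not equivalent to an effective divisor; the \emph{rank} of $D$ is $h^0(D)-1$. Put $h^1(D)=h^0(K-D)$, where $K(v)=\val(v)-2$. The Riemann--Roch theorem \cite{BN} says that $h^0(D)-h^1(D)=\deg(D)-g+1$.

\begin{definition}
A pair $(a,b)$ of positive integers is \emph{realized} on $G$ if some divisor $D$ has $h^0(D)\ge a$ and $h^1(D)\ge b$.
\end{definition}

This notion is symmetric in $a$ and $b$. Adding a chip does not decrease $h^0$, and removing one does not decrease $h^1$. Hence $(a,b)$ is realized if and only if there is a divisor of degree $g-1+a-b$ and rank at least $a-1$. Baker's conjecture says that this happens whenever $ab\le g$; the cases with $g-d+r\le0$ follow from Riemann--Roch.

\medskip

For an orientation $\OO$, let $\inn(S)$ and $\out(S)$ count the edges entering and leaving $S$. The divisor $D_\OO(v)=\indeg(v)-1$ has degree $g-1$, and
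\begin{equation}\label{OrientEq}
D_\OO(S)=m(S)-|S|+\inn(S) \ .
\end{equation}
The use of orientations and of \eqref{OrientEq} in divisor theory is developed in \cite{ABKS,Backman}.

\section{Potential theory and ranks of divisors}\label{PotentialSec}

\subsection{The maximum principle}

Given a total order $\prec$ on $V(G)$, let $\nu(v)+1$ be the number of edges joining $v$ to earlier vertices. By \cite[Theorem 3.3]{BN}, if $h^0(D)<a$ then there are an effective divisor $E$ with $\deg(E)<a$, an order $\prec$, and a function $y:V(G)\to\ZZ$ such that
\begin{equation}\label{Witness}
D-E\le\nu+\Delta(y) \ .
\end{equation}
For $x:V(G)\to\ZZ$ put $\xi_x(v,w)=x(v)-x(w)+[w\prec v]$. Then
\begin{equation}\label{CutEq}
(\nu+\Delta(x))(S)=m(S)-|S|+\sum_{vw:\ v\in S,\ w\notin S}\xi_x(v,w) \ .
\end{equation}
The \emph{$x$-order} lists the vertices by increasing value of $x$, with ties broken by $\prec$. Note that $\xi_x(v,w)\le0$ whenever $v$ precedes $w$ in the $x$-order.

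\begin{lemma}\label{RankLemma}
Let $\OO$ be an orientation and $F$ a divisor. If every ordering of $V(G)$ has an initial segment $S$ with $\inn(S)-F(S)\ge a$, then $h^0(D_\OO-F)\ge a$.
\end{lemma}

\begin{proof}
Otherwise \eqref{Witness} holds for $D=D_\OO-F$. Summing it over any initial segment $S$ of the $y$-order gives $\inn(S)-F(S)\le E(S)<a$, by \eqref{OrientEq} and \eqref{CutEq}.
\end{proof}

We now regard $y$ as an electric potential. Suppose that \eqref{Witness} holds for $D=D_{\OO'}-P$, where $\OO'$ is an orientation and $P$ is effective. For an edge $e=vw$ with $y(v)>y(w)$, define
\[
\delta_e=y(v)-y(w)\ ,\qquad z_e=\xi_y(v,w)-[\OO'\text{ directs }e\text{ towards }v] \ .
\]
Thus $z_e\ge\delta_e-1\ge0$, and $z_e$ plays the role of the current. For an interval $I$, let $|e|_I$ be the length of $[y(w),y(v)]\cap I$. On edges where $y$ is constant, all three quantities are set to zero.

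\begin{lemma}\label{CurrentLemma}
If $I$ has integer endpoints, then
\[
\sum_e z_e|e|_I\ \le\ |I|\,\bigl(a+P(\{y<\max I\})\bigr) \ .
\]
\end{lemma}

\begin{proof}
Sum \eqref{Witness} over $S=\{y\le j\}$. Since $\xi_y(w,v)=1-\xi_y(v,w)$, formulas \eqref{OrientEq} and \eqref{CutEq} show that the sum of $z_e$ over the boundary of $S$ is at most $E(S)+P(S)$. Add these inequalities for the integers $j$ with $\min I\le j<\max I$.
\end{proof}

\subsection{Expanders}

Let $0<\phi\le1$ and $W>1/\phi$.

\begin{definition}
A graph $H$ is a \emph{$(\phi,W)$-expander} if it is bridgeless and $\partial_H(S)\ge\phi\vol_H(S)$ whenever $\vol_H(S)\le W_H$, where $W_H=\min(W,m_H)$. A subset of $V(H)$ is \emph{large} if it has a component of volume greater than $W_H$.
\end{definition}

The next lemma is the standard expander decomposition (see, e.g., \cite{KVV}), with an extra step to remove bridges.

\begin{lemma}\label{DecompLemma}
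The vertices of a bridgeless graph $G$ can be partitioned so that each part either contains at most $1/\phi$ edges or induces a $(\phi,W)$-expander, and at most $6\phi m(\log_2W+3)$ edges join different parts.
\end{lemma}

\begin{proof}
Start with a single part. Split a part $A$ into its components if it is disconnected, and split it into $S$ and $A\setminus S$ if
\[
\partial_A(S)<\phi\min\bigl(\vol_A(S),\vol_A(A\setminus S),W\bigr) \ .
\]
In the second case let $s$ be the smaller of the two volumes, and charge $\phi\min(1,W/s)$ to each of the $s$ half-edges on that side. The successive values of $s$ seen by one half-edge drop by a factor of at least two. So when the process ends, at most $2\phi m(\log_2W+3)$ edges have been cut.

Consider a resulting part $A$, and direct each of its bridges away from a side of smaller volume. That side has volume at most $1/\phi$. The tree of $2$-edge-connected components of $A$ has a sink $B$. Split $A$ into $B$ and the components of $A\setminus B$. Each such component has at most $1/\phi$ edges and is attached to $B$ by one bridge. As $G$ is bridgeless, it is also incident to an edge that was cut earlier. This step therefore at most triples the number of cut edges. Finally, $B$ inherits the expansion of $A$, because adding to $S\subseteq B$ the components attached to it leaves the cut unchanged.
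\end{proof}

\begin{lemma}\label{ExpLemma}
Let $H$ be a $(\phi,W)$-expander with $\phi W_H\ge24$, and put $\sigma_H=\phi W_H/72$. There are an orientation of $H$ and an effective divisor $F_H$ on $H$, of degree at least $(\phi/72)^{25}m_H/18$, such that $s_H(S)=\inn_H(S)-F_H(S)$ has the following properties.
\begin{itemize}
\item[(a)] If $S$ is not large, then $s_H(S)\ge0$.
\item[(b)] Every ordering of a large set has an initial segment $S$ with $s_H(S)\ge\sigma_H$.
\end{itemize}
\end{lemma}

\begin{proof}
We work in $H$ throughout. By Seymour's theorem \cite{Seymour}, $H$ has an orientation carrying a circulation with values in $\{1,\dots,5\}$. For this orientation $\inn(S)\ge\partial(S)/6$ for every $S$.

Put $\epsilon=\phi/72$. We first find $F_H$ such that every connected set $Y$ satisfies
\begin{equation}\label{SparseEq}
F_H(Y)\le\max\bigl(1,\ \partial(Y)/12+\epsilon\vol(Y)\bigr) \ .
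\end{equation}
Select each half-edge independently with probability $p=\epsilon^{25}/18$, and place a chip at its vertex. A connected set which violates \eqref{SparseEq} and holds $j$ chips has $j\ge2$, $\partial(Y)\le12j$ and $\vol(Y)\le j/\epsilon$. At most $\epsilon^{-12j}$ connected sets obeying these two bounds contain a given vertex. Indeed, such a set can be explored from that vertex by asking, for at most $j/\epsilon$ edges in turn, whether the far end belongs to the set, and it is determined by the positions of the at most $12j$ negative answers. So, given that a half-edge is selected, the probability that its chip lies in a violating set is at most
\[
\sum_{j\ge2}\epsilon^{-12j}(6p/\epsilon)^{j-1}\le\sum_{j\ge2}(6p\epsilon^{-25})^{j-1}=\frac12 \ .
\]
Remove all such chips. What remains satisfies \eqref{SparseEq} and has expected degree at least $pm_H$, so a suitable $F_H$ exists.

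(a) The function $s_H$ is additive over components. For a nonempty connected $Y$ with $\vol(Y)\le W_H$, expansion and \eqref{SparseEq} give $F_H(Y)\le\max(1,\partial(Y)/6)\le\inn(Y)$.

(b) Let $S'$ be the shortest large initial segment, $v$ its last vertex, and $Y$ the component of $S'$ containing $v$. Put $Y'=Y\setminus\{v\}$ and $\beta=\max(\partial(Y),\partial(Y'))$. Since $Y'$ is not large, $\vol(Y')\le\beta/\phi$. Also $\val(v)\le2\beta$, so $W_H<\vol(Y)\le3\beta/\phi$. Hence $\beta\ge8$, and \eqref{SparseEq} gives $F_H(Y)\le\beta/8$. One of $Y$ and $Y'$ therefore has $s_H\ge\beta/6-\beta/8\ge\sigma_H$. By (a) the other components of $S'$ contribute nonnegatively, so one of $S'$ and $S'\setminus\{v\}$ is as required.
\end{proof}

\begin{corollary}\label{FamilyCor}
Let $\X$ be a family of vertex-disjoint subgraphs of $G$, each as in Lemma~\ref{ExpLemma} (the parameters may vary). Extend their orientations to an orientation $\OO$ of $G$, and put $F=\sum_HF_H$ and $\sigma=\min_H\sigma_H$. If $\Omega\subseteq V(G)$ contains a large subset of some $H\in\X$, then every ordering of $\Omega$ has an initial segment $S$ with $\inn(S)-F(S)\ge\sigma$.
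\end{corollary}

\begin{proof}
Take the shortest initial segment $S$ with $s_H(S)\ge\sigma_H$ for some $H$; it exists by (b). For any $H'$ with $s_{H'}(S)<\sigma_{H'}$, the set $S\cap V(H')$ is not large, by (b) and minimality. So all terms of $\sum_{H'}s_{H'}(S)$ are nonnegative, and this sum is at most $\inn(S)-F(S)$.
\end{proof}

\section{Random spanning trees and random divisors}\label{TreeSec}

\subsection{External activity}

Fix a vertex $q$ and an ordering of the edges. The \emph{external activity} $\ex(\T)$ of a spanning tree $\T$ is the number of edges outside $\T$ that are largest in their fundamental cycle. The Cori--Le Borgne bijection \cite{CL}, in the form given in \cite[\S5.2]{BS}, matches the divisor classes of degree $d$ with the spanning trees. The $q$-reduced divisor in the class matched with $\T$ has $d-g+\ex(\T)$ chips at $q$, so the class is effective exactly when $\ex(\T)\ge g-d$. (The resulting enumeration is due to Merino \cite{Merino}.) Below, $\T$ is a uniformly random spanning tree. The law of $\ex(\T)$ does not depend on the ordering.

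\begin{lemma}\label{RandomLemma}
If $\EE\,2^{-\ex(\T)}<2^{-b}n^{-a}$, then $(a,b)$ is realized.
\end{lemma}

\begin{proof}
Let $D$ be a uniformly random class of degree $g-1+a-b$. For each effective $E$ of degree $a-1$, the class of $D-E$ is uniform of degree $g-b$. It fails to be effective with probability at most $2^b\,\EE\,2^{-\ex(\T)}<n^{-a}$, and there are at most $n^a$ choices of $E$.
\end{proof}

\subsection{Closed walks}

The \emph{weight} of a walk through vertices $v_0,\dots,v_k$ is $\prod_{i<k}1/\val(v_i)$. A closed walk is \emph{essential} if its lift to the universal covering tree $\widetilde G$ is not closed. In this section $C_0$ and $C_1$ are sufficiently large absolute constants.

\begin{lemma}\label{WalkLemma}
Let $L$ and $\ell$ be positive integers and $M\ge1$, with $\ell\ge C_0L^3\log(2LM)$. Let $A$ be a nonempty set of vertices such that
\[
\vol(A)\le M\ ,\qquad K(A)\ge\vol(A)/L\ ,\qquad\partial(A)\le\vol(A)/\ell^2 \ .
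\]
Then the essential closed walks of length $2\ell$ in $A$ have total weight at least $1/(512L^2)$.
\end{lemma}

\begin{proof}
We have $m(A)-|A|=(K(A)-\partial(A))/2\ge\vol(A)/(4L)$. Starting from the subgraph induced by $A$, repeatedly delete a vertex of valence at most one, a component that is a cycle, or $8L$ consecutive vertices of valence two. Only the last operation can lower the number of edges minus the number of vertices. It does so by at most one, and it occurs at most $\vol(A)/(8L)$ times. We are left with a (possibly disconnected) subgraph $G_0$ having at least $\vol(A)/(8L)$ edges. Put $\omega(v)=\val_{G_0}(v)/\val(v)$, with $\omega=0$ outside $G_0$.

Consider the preimage of $G_0$ in $\widetilde G$, and measure valences and cuts in this forest. A finite subtree $S$ has $\partial(S)=2+\sum_{v\in S}(\val(v)-2)$. Its vertices of valence at least three thus have volume at most $3\partial(S)$, and its other vertices form at most $3\partial(S)$ paths with fewer than $8L$ vertices each. So $\vol(S)\le51L\,\partial(S)$ for all finite sets $S$ in the forest. Put $\gamma=\frac12(51L)^{-2}$. Cheeger's inequality \cite{Dodziuk} now gives, for finitely supported $f$ on $\widetilde G$ and with valences taken in $\widetilde G$,
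\[
\sum_{vw}(f(v)-f(w))^2\ge\gamma\sum_v\omega(v)\val(v)f(v)^2 \ .
\]
Equivalently, with $c=(1-\gamma\omega)\val$, the symmetric operator having entry $(c(v)c(w))^{-1/2}$ on each edge $vw$ of $\widetilde G$ has norm at most one. The diagonal entries of its $2\ell$-th power are at most one. Hence the inessential closed walks of length $2\ell$ from a given vertex with $\sum_{i<2\ell}\omega(v_i)\ge\theta$ have total weight at most $\exp(-\gamma\theta)$.

Call a walk of length $\ell$ \emph{good} if it stays in $A$ and the average of $\omega(v_1),\dots,\omega(v_{\ell-1})$ is at least $1/(8L)$. Start simple random walk from the distribution $\pi=\val/\vol(A)$ on $A$. Its law at every time is at most $\val/\vol(A)$, so it leaves $A$ within $\ell$ steps with probability at most $1/\ell$. Since $\omega$ has mean at least $1/(4L)$ under $\pi$, each $\omega(v_i)$ has mean at least $1/(4L)-1/\ell$. The walk is therefore good with probability at least $1/(8L)-2/\ell\ge1/(16L)$.

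Let $B(v,w)$ be the total weight of the good walks from $v$ to $w$. Reversal preserves goodness, so $B$ is self-adjoint on $L^2(\pi)$ and
\[
\operatorname{tr}(B^2)\ge\langle\mathbf 1,B\mathbf 1\rangle^2\ge1/(256L^2) \ .
\]
Inessential walks contribute at most $M\exp(-\gamma(\ell-1)/(4L))\le1/(512L^2)$ to this trace.
\end{proof}

\subsection{A lower tail bound}

\begin{proposition}\label{TreeProp}
Let $\Lambda,M\ge2$, let $\ell\ge C_1\Lambda^3\log(\Lambda M)$ be an integer, and assume $m\le\Lambda g$. Suppose that there are disjoint sets of vertices $A_i$ with
\[
m(A_i)\le M\ ,\qquad\sum_iK(A_i)\ge g/2\ ,\qquad\sum_i\partial(A_i)\le m/\ell^3 \ .
\]
Then $\EE\,2^{-\ex(\T)}\le\exp(-g/(M\ell^8))$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $R$ be any set with $\vol(R)\le m/\ell^3$, and put $L=\lceil24\Lambda\rceil$. Over the sets $A_i\setminus R$, the sum of $K$ is at least $g/3$ and the sum of $\partial$ is at most $2m/\ell^3$. The sets with $K<\vol/L$ contribute at most $2m/L\le g/12$ to the first sum. The sets with $\partial>\vol/\ell^2$ have total volume at most $2m/\ell\le g/12$. Every other set has volume at most $4M$, so Lemma~\ref{WalkLemma} applies to at least $g/(24M)$ of them. Thus the essential closed walks of length $2\ell$ avoiding $R$ have total weight at least $Z=200g/(M\ell)$.

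For $v\notin R$, let $V_v$ consist of the vertices outside $R$ of valence at most $\val(v)$. Let $q_v$ be the weight of the essential closed walks of length $2\ell$ that start at $v$ and stay in $V_v$. Rotating each walk to start at a vertex of largest valence shows that $\sum_vq_v\ge Z/(2\ell)$. So some $v\notin R$ satisfies
\begin{equation}\label{StartEq}
q_v\ge\frac{Z\val(v)}{4\ell m} \ .
\end{equation}

\emph{Step 2.} Join a new vertex $o$ to every $v$ by an edge of conductance $\val(v)/(2\ell-1)$. We generate the weighted random spanning tree $\T^+$ of this network by Wilson's cycle popping \cite{Wilson}. Each vertex of $G$ has a stack of independent cards. A card points to $o$ with probability $1/(2\ell)$, and otherwise along a uniformly random incident edge of $G$. Cycles formed by top cards are removed, in any order, until none is left; the top cards then form $\T^+$.

We reveal cards in a sequence of trials. Before a trial, let $R$ be the set of vertices whose current top card has been revealed, and choose $v$ as in \eqref{StartEq}. Follow the top cards from $v$, popping each cycle as it appears, so that the current path is the loop erasure of a random walk. End the trial as soon as a card points out of $V_v$ (possibly to $o$) or $2\ell$ cards have been revealed. This increases $\vol(R)$ by at most $2\ell\val(v)$. We may therefore continue until the valences of the starting vertices add up to more than $m/(2\ell^4)$, and then we stop.

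Say that the current path has a \emph{chord} if an edge not on the path joins its last vertex to another of its vertices. A trial \emph{succeeds} if it ends with a card pointing to $o$ at a moment when the path has a chord. Such a path is never popped, so it lies in $\T^+$, and the paths of different successful trials are disjoint. Every essential closed walk traverses a chord of its loop erasure at some step, since otherwise loop erasure would only remove backtracking. Stopping just before the first such step, we see that a trial succeeds with conditional probability at least
\[
\frac1{2\ell}\Bigl(1-\frac1{2\ell}\Bigr)^{2\ell-1}q_v\ \ge\ \frac{q_v}{6\ell} \ .
\]
Thus the conditional success probabilities $p_i$ of the trials always have sum at least $Z/(48\ell^6)$.

\emph{Step 3.} For a set of edges $X$, let $N(X)$ be the largest number of vertex-disjoint cycles of $G$, of length at most $2\ell$, each having at most one edge outside $X$. Put $s=1/(4\ell)$. If $N_j$ counts the successes among the first $j$ trials, then $(1-s)^{N_j}\exp(s\sum_{i\le j}p_i)$ is a supermartingale. Hence
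\[
\EE\,(1-s)^{N(\T^+)}\le\exp(-Z/(192\ell^7))\le\exp(-g/(M\ell^8)) \ .
\]
By the theorem of Feder and Mihail \cite{FM} (see \cite[\S4.2]{LP}), deleting an edge that is not a bridge stochastically increases the random spanning tree on the remaining edges. Delete all but one of the edges at $o$. Since $N$ is increasing, the displayed bound also holds for $\T$.

Finally, order the edges uniformly at random, independently of $\T$. In each of the $N(\T)$ disjoint cycles, the edge outside $\T$ is the largest with probability at least $1/(2\ell)$, and these events are independent. Therefore $\EE\,2^{-\ex(\T)}\le\EE\,(1-s)^{N(\T)}$.
\end{proof}

\section{Energy minimization and the main theorem}\label{EnergySec}

\begin{theorem}\label{MainThm}
There is an absolute constant $C$ with the following property. Let $G$ be a graph of genus $g\ge1$ with $m\le\Lambda g$ edges, where $\Lambda\ge2$. If
\[
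\min(r+1,\,g-d+r)\ge\Lambda^C\qquad\text{and}\qquad(r+1)(g-d+r)\le\Lambda g \ ,
\]
then $G$ has a divisor of degree $d$ and rank at least $r$.
\end{theorem}

Suppose that no such $C$ exists. Then there is a sequence of quadruples $(G,a,b,\Lambda)$ such that $(a,b)$ is \emph{not} realized on $G$, while
\[
a\to\infty\ ,\qquad 2\le\Lambda\le a^{o(1)}\ ,\qquad a\le b\ ,\qquad m\le\Lambda g\ ,\qquad ab\le\Lambda g \ .
\]
For the rest of this section we work with the sufficiently late terms of this sequence. We write $x\lesssim y$ if $x\le a^{o(1)}y$, and $x\ll y$ if $x\le a^{-c}y$ for some constant $c>0$. In particular $a\le b\lesssim m/a$.

The two ends of a bridge are linearly equivalent, so contracting it induces a bijection of divisor classes that preserves degree and effectivity. We may therefore assume that $G$ is bridgeless.

\subsection{Blocks and plateaus}

Put $\ell=\lceil(\Lambda\log a)^4\rceil$, $\phi=\ell^{-4}$ and $W=72a/\phi$.

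\begin{definition}
A \emph{block} is a subgraph $H$ of $G$ which is a $(\phi,W)$-expander with $a/\ell^9\le m_H<W$.
\end{definition}

Lemma~\ref{ExpLemma} gives $\sigma_H\gtrsim a$ and $\deg(F_H)\gtrsim a$ for every block. Also every block has diameter $\lesssim1$, because the volume of a ball grows by a factor of at least $1+\phi$ at each step until it exceeds half the total.

\begin{definition}
A \emph{$(t,Q)$-plateau} consists of a partition $\A$ of $V(G)$, a function $h:V(G)\to\{0,\dots,t\}$, and a family $\X$ of vertex-disjoint blocks, such that:
\begin{itemize}
\item[(i)] $|\X|\gtrsim m/a$, and $h=t$ on every block of $\X$;
\item[(ii)] each block of $\X$ lies in one part, and each part contains at most $Q$ of them;
\item[(iii)] the energy $\E_h=\sum_{A\in\A}\E(\Delta(h\chi_A))$ satisfies $\E_h\ll mt$.
\end{itemize}
\end{definition}

Powers of $a$ used as parameters are understood to be rounded to integers.

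\begin{proposition}\label{StartProp}
There is an $(a^{0.02},a^{0.05})$-plateau.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{DecompLemma} with parameters $\phi_1=a^{-0.03}$ and $W_1=72a/\phi_1$, and call the partition $\A$. It cuts $\lesssim ma^{-0.03}$ edges. Inside each resulting expander with fewer than $W_1$ edges, apply the lemma again with parameters $\phi$ and $W$. Altogether $o(m/\ell^3)$ edges are cut. Each part of the refined partition is of one of three kinds: a block; a \emph{small} part, with fewer than $a/\ell^9$ edges; or a \emph{big} part, meaning a $(\phi_1,W_1)$-expander with at least $W_1$ edges or a $(\phi,W)$-expander with at least $W$ edges.

Suppose that the big parts contain at least $g/10$ edges. Each has $\sigma_H=a$, so Corollary~\ref{FamilyCor} and Lemma~\ref{RankLemma} give $h^0(D_\OO-F)\ge a$. By Riemann--Roch,
\[
h^1(D_\OO-F)\ge\deg(F)\gtrsim ga^{-0.75}\gg b \ .
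\]
Then $(a,b)$ is realized, a contradiction.

Suppose that the sum of $K$ over the small parts is at least $g/2$. Proposition~\ref{TreeProp} with $M=a/\ell^9$ gives $\EE\,2^{-\ex(\T)}\le\exp(-g\ell/a)$. We have $b\le\Lambda g/a$. We also have $a\log n\le5\Lambda(g/a)\log a$ if $g\le a^4$, and $a\log n\le g/a$ otherwise. So Lemma~\ref{RandomLemma} applies, and again $(a,b)$ is realized.

Since $\deg(K)=2g-2$ and $K(S)\le2m(S)+\partial(S)$, it follows that the blocks contain at least $g/2$ edges. They form a family $\X$ with $|\X|\gtrsim m/a$, and each part of $\A$ contains $\lesssim a^{0.03}$ of them. Let $h$ be the constant $t=a^{0.02}$. Then $\E_h\lesssim t^2ma^{-0.03}\ll mt$.
\end{proof}

\begin{lemma}\label{BoundLemma}
If there is a $(t,Q)$-plateau with $Q\ll a$, then $t\ll a^2Q^2$.
\end{lemma}

\begin{proof}
The number $N$ of parts containing a block satisfies $N\gtrsim m/(aQ)$, and in particular $N\ge2$. For each such part $A$, the function $h\chi_A$ falls from $t$ to $0$ along a path with at most $|A|$ edges. By Cauchy--Schwarz and $n\le m$,
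\[
mt\gg\E_h\ge\sum_A\frac{t^2}{|A|}\ge\frac{t^2N^2}{n}\gtrsim\frac{t^2m}{a^2Q^2} \ ,
\]
where the sum runs over these $N$ parts.
\end{proof}

The next proposition makes $t$ grow much faster than $Q$. Its proof occupies \S\S\ref{MinSec}--\ref{RaiseSec}.

\begin{proposition}\label{RaiseProp}
Suppose that there is a $(t,Q)$-plateau, and let $T,t',Q'$ be integers with
\[
1\ll t\le T\ ,\qquad Q\ll T\ ,\qquad\frac{QT}t+\frac aT\ll Q'\ll a\ ,\qquad1\ll t'\ll T\min(T,Q') \ .
\]
Then there is a $(t',Q')$-plateau.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Start from Proposition~\ref{StartProp}. Proposition~\ref{RaiseProp} with $T=a^{0.5}$ gives an $(a^{0.9},a^{0.6})$-plateau. Apply it five more times, each time with $T=t$, $t'=ta^{0.6}$ and $Q'=Qa^{0.01}$. We obtain an $(a^{3.9},a^{0.65})$-plateau, contradicting Lemma~\ref{BoundLemma}.
\end{proof}

\subsection{The minimization problem}\label{MinSec}

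Fix a plateau $(\A,h,\X)$ and parameters as in Proposition~\ref{RaiseProp}. Let $\OO$, $F$ and $\sigma\gtrsim a$ be given by Corollary~\ref{FamilyCor} for the family $\X$. As in \cite[\S4]{BS}, we minimize an energy and use the fact that firing a set of vertices cannot lower it.

\begin{lemma}\label{MinLemma}
There are an orientation $\OO'$ and, for each $A\in\A$, a function $u_A:V(G)\to\{0,\dots,t\}$ vanishing outside $A$, with the following properties.
\begin{itemize}
\item[(a)] $D_{\OO'}-\Delta(u_A)\ge D_\OO-F$ at every vertex where $u_A>0$.
\item[(b)] For all but $o(|\X|)$ blocks $H\in\X$, the set $\{v\in V(H):u_A(v)>t/2\}$ is large, where $A$ is the part containing $H$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Fix $A$. Write $\nabla_eu$ for the value of $u$ at the head of $e$ minus its value at the tail. Here edges inside $A$ are directed by $\OO$, and edges with one end in $A$ are regarded as pointing into $A$. Among the functions with values in $\{0,\dots,t\}$ that vanish outside $A$, let $u_A$ minimize
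\[
J_A(u)=\frac12\sum_e\nabla_eu\,(\nabla_eu+1)+\sum_{v\in A}F(v)(t-u(v)) \ .
\]
For $S\subseteq\{u_A>0\}$, minimality gives
\[
0\le J_A(u_A-\chi_S)-J_A(u_A)=F(S)+\out_A(S)-\Delta(u_A)(S) \ .
\]
Put $c(v)=\indeg_A(v)-F(v)+\Delta(u_A)(v)$. The inequality says that
\[
\sum_{v\in S}c(v)\le m(S)+\inn_A(S)+\out_A(S) \ ,
\]
and the right side counts the edges inside $A$ that meet $S$. By Hall's theorem (as in \cite{Hakimi}), the edges inside $A$ can be reoriented so that at least $c(v)$ of them point to $v$ whenever $u_A(v)>0$. Do this in every part, keeping $\OO$ on the edges between parts. The result is $\OO'$.

(b) Every term of $J_A$ is nonnegative, and $\sum_AJ_A(u_A)\le\sum_AJ_A(h\chi_A)\le\E_h$. Since $j^2\le2j(j+1)+1$, we get $\sum_A\sum_e(\nabla_eu_A)^2\le4\E_h+2m$. Hence $\sum_A\sum_e|\nabla_eu_A|=O(m\sqrt t)$. By averaging, there is $\tau_0\in[t/2,3t/4]$ for which the sets $U_A=\{u_A>\tau_0\}$ satisfy
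\[
\sum_A\partial(U_A)=O(m/\sqrt t)\ll m \ .
\]
Moreover $\sum_AF(A\setminus U_A)\le4\E_h/t\ll m$. If $H$ lies in $A$ and $U_A\cap V(H)$ is not large, then Lemma~\ref{ExpLemma}(a) gives $\deg(F_H)\le\partial_H(U_A)+F_H(A\setminus U_A)$. As $\deg(F_H)\gtrsim a$, the number of such blocks is $\ll m/a$.
\end{proof}

Let $\X_1$ consist of the blocks that satisfy (b) and lie in a part $A$ with $\vol(A)\le\sigma T/16$. The second condition excludes at most $32mQ/(\sigma T)\ll m/a$ blocks, so $|\X_1|\gtrsim m/a$. Put $\lambda=\lceil2b/|\X_1|\rceil\lesssim1$.

\subsection{The potential of an obstruction}

Let $\Y\subseteq\X_1$ be any subfamily with $|\Y|\ge|\X_1|/2$. Let $P$ be a divisor with $\lambda$ chips on one vertex of each block of $\Y$ and no other chips. Since $\deg(P)\ge b$, we have $h^1(D_{\OO'}-P)\ge b$. As $(a,b)$ is not realized, $h^0(D_{\OO'}-P)<a$. Choose $E$, $\prec$ and $y$ satisfying \eqref{Witness} for this divisor. For $k\in\ZZ$ define
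\begin{align*}
N_k&=\#\{H\in\Y:\min\nolimits_Hy<kT\}\ ,\qquad R_k=a+\lambda N_k\ ,\\
M_k&=\#\{H\in\Y:\min\nolimits_Hy<(k+1)T,\ \max\nolimits_Hy\ge kT\} \ .
\end{align*}
We show that few blocks can be at nearly the same potential.

\begin{lemma}\label{BandLemma}
Uniformly in $\Y$ and $k$,
\[
M_k\lesssim\Bigl(\frac{QT}t+\frac aT\Bigr)\frac{R_{k+3}}a \ .
\]
\end{lemma}

\begin{proof}
Let $I=[(k-4)T,(k+3)T]$. Lemma~\ref{CurrentLemma} gives
\begin{equation}\label{BudgetEq}
\sum_ez_e|e|_I\le7TR_{k+3} \ .
\end{equation}
Call a block counted by $M_k$ \emph{flat} if its values of $y$ lie in $[(k-1)T,(k+2)T]$. If it is not flat, then it contains a path with $\lesssim1$ edges along which $y$ crosses a subinterval of $I$ of length $T$. One edge of this path has $|e|_I\gtrsim T$, and hence $z_e\gtrsim T$. By \eqref{BudgetEq} there are $\lesssim R_{k+3}/T$ such blocks.

Now let $A$ be a part containing a flat block $H$. Let $Z_A$ be the sum of $z_e|e|_I$ over the edges whose end with the larger value of $y$ lies in $A$. We claim that
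\begin{equation}\label{DrainEq}
\sigma/2\le E(A)+10Z_A/t \ .
\end{equation}
Granting this, \eqref{BudgetEq} shows that there are at most $2(a+70TR_{k+3}/t)/\sigma\lesssim TR_{k+3}/(at)$ such parts. Each contains at most $Q$ blocks, and the lemma follows.

To prove \eqref{DrainEq}, put $u=u_A$ and $x=y-u$. Choose $\tau\in[0,t/2]$ and $\theta\in[(k-2)T,(k-1)T]$ uniformly at random, and let
\[
\Omega=\{v:\ u(v)>\tau,\ \ y(v)+u(v)>\theta\}\subseteq A \ .
\]
The large set $\{v\in V(H):u(v)>t/2\}$ is contained in $\Omega\cap\{x\le(k+2)T\}$. By Corollary~\ref{FamilyCor}, the $x$-order on $\Omega$ has an initial segment $S$ on which $x\le(k+2)T$, with $\inn(S)-F(S)\ge\sigma$. Since $0\le u\le T$, the values of $y$ on $S$ lie in $[(k-3)T,(k+3)T]$.

By Lemma~\ref{MinLemma}(a) and \eqref{Witness}, we have $D_\OO-F\le\nu+\Delta(x)+P+E$ on $S$. Sum over $S$ and use \eqref{OrientEq} and \eqref{CutEq}. Edges from $S$ to $\Omega\setminus S$ contribute nonpositively, so
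\begin{equation}\label{LeakEq}
\sigma\le P(A)+E(A)+\sum_{vw:\ v\in S,\ w\notin\Omega}\max(\xi_x(v,w),0) \ .
\end{equation}
Consider an edge $e=vw$ that gives a positive term $\xi=\xi_x(v,w)$ for some $\tau$ and $\theta$. Put $\delta=y(v)-y(w)$ and $\mu=u(v)-u(w)$. Positivity of $\xi$ implies $\delta\ge\mu$. There are two ways in which $w$ can lie outside $\Omega$.

\emph{Case 1: $u(w)\le\tau<u(v)$.} Then $\delta\ge\mu\ge1$ and $z_e\ge\xi+\mu-1\ge\xi$. Since $y(v)\in[(k-3)T,(k+3)T]$, we have $|e|_I\ge\min(\delta,T)\ge\mu$. This case has probability at most $2\mu/t$, so its expected contribution is at most $2z_e|e|_I/t$.

\emph{Case 2: $(y+u)(w)\le\theta<(y+u)(v)$.} Then $1\le\delta+\mu\le2\delta$, so $\delta\ge1$ and $\xi\le\delta-\mu+1\le2\delta$. Again $|e|_I\ge\min(\delta,T)$, so this case has probability at most $2|e|_I/T$. If $\delta\ge2$, then $\xi\le4z_e$. If $\delta=1$, then $\xi\le2$ and $|e|_I=1$. The expected contribution is thus at most $8z_e|e|_I/T+4/T$.

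Taking expectations in \eqref{LeakEq} and using $t\le T$, we get
\[
\sigma\le P(A)+E(A)+10Z_A/t+4\vol(A)/T \ .
\]
Here $P(A)\le\lambda Q\le\sigma/4$ because $Q\ll a$, and $4\vol(A)/T\le\sigma/4$ by the definition of $\X_1$. This proves \eqref{DrainEq}.
\end{proof}

\begin{lemma}\label{CutoffLemma}
There are subfamilies $\Y''\subseteq\Y'\subseteq\Y$ and a function $\psi:V(G)\to[0,1]$ such that:
\begin{itemize}
\item[(a)] $|\Y'|/2\le|\Y''|\le Q'<|\Y'|$;
\item[(b)] $\psi=1$ on the blocks of $\Y''$, and $\psi=0$ on the blocks of $\Y\setminus\Y'$;
\item[(c)] the sum of $(\psi(v)-\psi(w))^2$ over the edges with $|\psi(v)-\psi(w)|>1/T$ is at most $8a/T$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{BandLemma} and the hypotheses of Proposition~\ref{RaiseProp},
\[
R_{k+1}-R_k\le\lambda M_k\le R_{k+3}/8\qquad\text{for all }k.
\]
The sequence $R_k$ is eventually constant, so downward induction gives $R_{k+1}\le2R_k$ for all $k$.

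Since $|\Y|\gtrsim a\gg Q'$, there is a largest $k$ with $N_k\le Q'$. For this $k$ we have $R_k\le2a$, so $R_{k+3}\le16a$, and Lemma~\ref{BandLemma} gives $M_k\le Q'/2$. Let $\Y'$ consist of the blocks with $\min_Hy<(k+1)T$, and $\Y''$ of those with $\max_Hy<kT$. Then $|\Y'|=N_{k+1}>Q'$ and $|\Y''|=N_{k+1}-M_k\le N_k$, which gives (a).

The function $\psi=\min(1,\max(0,k+1-y/T))$ satisfies (b). It changes by $|e|_I/T$ across an edge $e$, where now $I=[kT,(k+1)T]$. If this exceeds $1/T$, then $|e|_I\le\delta_e\le2z_e$. So (c) follows from Lemma~\ref{CurrentLemma} and $R_{k+1}\le4a$.
\end{proof}

\subsection{Raising the plateau}\label{RaiseSec}

\begin{proof}[Proof of Proposition~\ref{RaiseProp}]
Start with $\Y=\X_1$. As long as $|\Y|\ge|\X_1|/2$, apply Lemma~\ref{CutoffLemma} and remove $\Y'$ from $\Y$. This produces functions $\psi_1,\dots,\psi_p$ and families $\Y''_1,\dots,\Y''_p$, with $p\le|\X_1|/Q'\lesssim m/(aQ')$. The union $\X'$ of these families has at least $|\X_1|/4$ members. Put
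\[
\eta_j=\max\bigl(0,\ \min(2\psi_j-1,\ 1-2\psi_1,\ \dots,\ 1-2\psi_{j-1})\bigr) \ .
\]
These functions have disjoint supports, and $\eta_j=1$ on the blocks of $\Y''_j$. Take the supports as the parts of a new partition, with one more part for any remaining vertices, and let $h'=\sum_j\lfloor t'\eta_j\rfloor$. Conditions (i) and (ii) for a $(t',Q')$-plateau hold.

At most two of the $\eta_j$ are nonzero at an end of a given edge $vw$, and each changes by at most $2\max_i|\psi_i(v)-\psi_i(w)|$ across it. By Lemma~\ref{CutoffLemma}(c),
\[
\E_{h'}\lesssim m+t'^2\Bigl(\frac m{T^2}+\frac{pa}T\Bigr)\lesssim m+\frac{mt'^2}{T\min(T,Q')}\ll mt' \ ,
\]
which is condition (iii).
\end{proof}

\section{Some applications}\label{AppSec}

Throughout this section, $C$ is the constant of Theorem~\ref{MainThm}.

\subsection{Graphs of large average valence}

\begin{theorem}\label{DenseThm}
There is an absolute constant $C'$ such that every graph with $g\ge C'n$ satisfies Baker's conjecture: for all integers $r,d\ge0$ with $(r+1)(g-d+r)\le g$, it has a divisor of degree $d$ and rank at least $r$.
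\end{theorem}

\begin{proof}
Put $a_0=\lceil2^C\rceil$ and $C'=a_0^2$, and note that $m\le2g$. We must realize every pair $(a,b)$ with $a\le b$ and $ab\le g$.

If $b\ge n-1$, take $a-1$ chips at every vertex. This divisor has rank at least $a-1$ and degree at most $(a-1)(b+1)\le g-1+a-b$, so $(a,b)$ is realized.

If $b<n-1$, put $a'=\max(a,a_0)$ and $b'=\max(b,a_0)$. Either $(a',b')=(a,b)$, or $a'b'\le a_0^2n$. In both cases $a'b'\le g$. Theorem~\ref{MainThm} with $\Lambda=2$ realizes $(a',b')$, and hence also $(a,b)$.
\end{proof}

\subsection{Sparse graphs}

\begin{corollary}\label{StableCor}
Let $a_0=\lceil3^C\rceil$, and let $G$ have minimum valence at least three. Then $G$ has a divisor of degree $d$ and rank at least $r$ in each of the following cases:
\begin{itemize}
\item[(a)] $(r+1)(g-d+r)\le g$ and $\min(r+1,\,g-d+r)\ge a_0$;
\item[(b)] $(r+1)(g-d+r)\le g/a_0^2$.
\end{itemize}
\end{corollary}

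\begin{proof}
Here $m\le3g$, so (a) follows from Theorem~\ref{MainThm} with $\Lambda=3$. For (b), replace each of $r+1$ and $g-d+r$ by $a_0$ if it is smaller than $a_0$, and apply (a).
\end{proof}

In degree $g-1$ the conjecture predicts rank $\lfloor\sqrt g\rfloor-1$. For the graphs considered here the true exponent is larger.

\begin{corollary}\label{HalfCor}
There is an absolute constant $c>0$ such that every graph of sufficiently large genus $g$ with at most $g^{1+c}$ edges has a divisor of degree $g-1$ and rank at least $g^{1/2+c}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{MainThm} with $\Lambda=g^{1/(3C)}$ and $r+1=\lfloor\sqrt{\Lambda g}\rfloor$, and take $c=1/(7C)$.
\end{proof}

In particular, asymptotic Brill--Noether existence at the half-canonical degree, in the sense of \cite{Man2}, holds for every family of graphs of minimum valence at least three. The spectral, regularity and parity hypotheses of \cite{Man2} are not needed.

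\begin{remark}\label{LimitRmk}
Theorem~\ref{MainThm} produces divisors beyond the range \eqref{BNineq}. Generic chains of loops have no such divisors \cite{CDPR}, and they can be realized with $O(g^2)$ edges. So the theorem cannot hold without some restriction on $m/g$, and the remaining cases of Baker's conjecture need a different argument. We have not tried to compute $C$.
\end{remark}

\end{document}
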